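# Yang–Mills minimizers on the projective plane and the quadric

Claude

*Autonomous unpublished manuscript*

**Contents**

1 – Introduction

2 – Prioritary sheaves

3 – Minimizing connections

## 1. Introduction

The direct method for the Yang–Mills functional on a closed four-manifold was developed by S. Sedlacek in [Se]. Recall that the *energy* of a unitary connection $A$ on a Hermitian vector bundle $E$ is
$$e(A)=-\frac1{8\pi^2}\int \operatorname{tr}(F_A\wedge *F_A).$$
We call $A$ a *minimizer* if it has the least energy among all unitary connections on $E$. A minimizing sequence has a weak limit, but the limit may live on another bundle. The problem is therefore to compute the infimum, to decide whether it is attained, and to describe the minimizers. We solve it here, in every rank, on the compact simply connected homogeneous four-manifolds.

These manifolds are the round sphere $S^4$, the plane $\mathbb P^2$ with the Fubini–Study metric, and the quadric $Q=\mathbb P^1\times\mathbb P^1$ with a product of round metrics of arbitrary radii (cf. [Is]). On $S^4$ the answer is classical, since every bundle carries a self-dual or anti-self-dual connection [AHS]. From now on $X$ is $\mathbb P^2$ or $Q$, with its complex orientation, and the metric is scaled so that the Kähler class satisfies $\omega^2=1$. Stability always means slope stability with respect to $\omega$.

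A Hermitian bundle of rank $r\geq2$ on $X$ is determined by its *class* $v=(r,c_1,\mathrm{ch}_2)$, where $\mathrm{ch}_2=c_1^2/2-c_2$. Let $m(v)$ be the infimum of the energy on this bundle, and put $\mu=c_1\cdot\omega/r$. Chern–Weil theory gives
$$m(v)\ \geq\ r\mu^2-\mathrm{ch}_2(v). \tag{1}$$
This bound is achieved by a connection exactly when there is a polystable holomorphic bundle of class $v$ [Do], [UY], [Ko]. There are many classes for which neither (1) nor its analogue for the opposite orientation is sharp.

A direct sum of line bundles $\bigoplus\mathcal O(a_i)$ on $\mathbb P^2$ is *balanced* if the $a_i$ differ by at most $1$. A sum $\bigoplus\mathcal O(a_i,b_i)$ on $Q$ is balanced if this holds for both the $a_i$ and the $b_i$. We say that $v$ is *admissible* if $c_2(v)\geq c_2(W)$ for some balanced bundle $W$ with the same rank and first Chern class.

Complex conjugation in the second factor is an orientation reversing isometry $\sigma$ of $Q$. It preserves balanced classes and changes the sign of $\mathrm{ch}_2$, so one of $v$, $\sigma^*v$ is always admissible. On $Q$ admissibility is thus no restriction.

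The prioritary sheaves of an admissible class $v$ form a non-empty irreducible stack (cf. § 2.2). One can therefore speak of the generic one.

**Theorem A.** *Let $v$ be an admissible class of rank $r\geq 2$. Let $r_i$, $\mu_i$ be the ranks and slopes of the Harder–Narasimhan factors of the generic prioritary sheaf $G$ of class $v$.*

*1 – We have*
$$m(v)=\sum_i r_i\mu_i^2-\mathrm{ch}_2(v).$$

*2 – Every minimizer of class $v$ is integrable. The minimizers are exactly the direct sums of Hermitian–Einstein connections on stable bundles $V_j$ such that $\bigoplus V_j$ has class $v$ and the same Harder–Narasimhan polygon as $G$.*

*3 – If $G$ is not semistable, there is no bubbling: every weak limit of a minimizing sequence is a minimizer of class $v$.*

The closest earlier result is due to M. Stern [St], who extended work of Bourguignon and Lawson [BL] on groups of small rank. He shows that on a compact homogeneous four-manifold, the self-dual and anti-self-dual curvatures of a local minimizer take values in two commuting parallel subbundles of the adjoint bundle. Our proof relies on this theorem. It does not determine the energy or give existence, and it allows sums and tensor products of non-abelian instantons of opposite dualities. Theorems A and B show that these never minimize.

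For connections compatible with one fixed holomorphic structure, the infimum is given by the Harder–Narasimhan type of that structure ([AB] for curves, [DW] for Kähler surfaces). Theorem A concerns all connections, integrable or not. On general four-manifolds, minimizing sequences are analysed in [HTY], and H. Yin [Yi] obtains $SO(3)$ minimizers under additional hypotheses. In our setting the existence question has the following answer.

**Theorem B.** *Let $E$ be a Hermitian bundle of rank $r\geq2$ and class $v$ on $X$.*

*1 – There is a minimizer on $E$ if and only if $E$ is not of the form $E_0\otimes L$, with $L$ a line bundle, $c_1(E_0)=0$, and*
$$c_2(E_0)=1\ \text{ if } X=\mathbb P^2,\qquad c_2(E_0)=\pm1\ \text{ if } X=Q.$$

*2 – If $X=\mathbb P^2$ and $v$ is not admissible, then $m(v)=\mathrm{ch}_2(v)$, and the minimizers are the self-dual connections.*

Part 2 follows from known results on self-dual connections [Ta], [Bu], and is included to complete the list. The absence of $SU(2)$ instantons in the excluded classes is also well known. Every $PU(r)$-bundle on $X$ lifts to $U(r)$, and the energy splits into a trace part and a trace-free part. The theorems therefore cover the groups $SU(r)$ and $PU(r)$ as well.

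On $\mathbb P^2$, Theorem A can be made explicit by means of exceptional bundles, that is, stable bundles $F$ with $\operatorname{Ext}^1(F,F)=0$. The discriminant of $v$ is $\Delta=\mu^2/2-\mathrm{ch}_2/r$. If $t$ is the fractional part of $\mu$, then $v$ is admissible if and only if $\Delta\geq-t(1-t)/2$.

Let $r_F$, $\mu_F$ and $\Delta_F=\frac12(1-r_F^{-2})$ be the rank, slope and discriminant of an exceptional bundle $F$. Let $x_F$ be the smaller root of $x^2-3x+r_F^{-2}$. By [DLP], each rational number $\mu$ satisfies $|\mu-\mu_F|<x_F$ for exactly one $F$. For this $F$, and with $P(x)=\frac12(x+1)(x+2)$, put as in [DLP] and [Dr]
$$\delta(\mu)=P(-|\mu-\mu_F|)-\Delta_F,\qquad \delta'(\mu)=\delta(\mu)-\frac1{r_F^2}\Big(1-\frac{|\mu-\mu_F|}{x_F}\Big).$$
We have $\delta'(\mu_F)=\Delta_F$, and $\delta'(\mu)$ is irrational if $\mu\neq\mu_F$. So the three cases below cover all admissible classes.

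**Theorem C.** *Let $v$ be an admissible class of rank $r\geq2$ on $\mathbb P^2$, and let $F$ be as above.*

*1 – Suppose that $\Delta\geq\delta(\mu)$, or that $\mu=\mu_F$ and $\Delta\geq\Delta_F$. Then*
$$m(v)=r\Big(\frac{\mu^2}2+\Delta\Big),$$
*and the minimizers are the Hermitian–Einstein connections.*

*2 – Suppose that $\mu\neq\mu_F$ and $\delta'(\mu)<\Delta<\delta(\mu)$. Put $\lambda=r_F^2(\delta(\mu)-\Delta)$ and $p=\lambda r/r_F$. Then*
$$m(v)=r\Big(\frac{\mu^2}2+\Delta+\frac{\lambda}{1-\lambda}(\mu-\mu_F)^2\Big).$$
*The minimizers correspond to the bundles $F^{\oplus p}\oplus U$, where $U$ is any polystable bundle of class $v-p[F]$.*

*3 – Suppose that $\Delta<\delta'(\mu)$. Then the minimizer is unique up to gauge equivalence. It corresponds to $E_0^{\oplus n_0}\oplus E_1^{\oplus n_1}\oplus E_2^{\oplus n_2}$, where $(E_0,E_1,E_2)$ is a triad of exceptional bundles (cf. § 3.6) such that $v=\sum n_i[E_i]$ with $n_i\geq0$. We have*
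$$m(v)=\sum_{i=0}^2 n_i\,\frac{c_1(E_i)^2+\operatorname{rk}(E_i)^2-1}{2\operatorname{rk}(E_i)}.$$

For example, if $(r,c_1,c_2)=(3,-1,1)$, the only minimizer is the connection on $\Omega^1(1)\oplus\mathcal O$. Its energy is $1$, whereas (1) gives $5/6$. The class $(r,c_1,c_2)=(4,-1,2)$ falls under case 2 with $F=\mathcal O$. Here $m(v)=11/6$, whereas (1) gives $7/4$.

The main point is the lower bound in Theorem A. We first replace the self-dual factors of a limit connection by sums of line bundles, which lowers the energy. We then allow fractional multiplicities and twist the stable summands towards one another, until their sum is prioritary. Irreducibility of the stack of prioritary sheaves lets us compare this sum with the generic sheaf.

**Notation**

For a sheaf $E$ of positive rank we put
$$\deg E=c_1(E)\cdot\omega,\qquad \nu(E)=\frac{c_1(E)}{\operatorname{rk}E},\qquad \mu(E)=\nu(E)\cdot\omega,\qquad \Delta(E)=\frac{\nu(E)^2}2-\frac{\mathrm{ch}_2(E)}{\operatorname{rk}E}.$$
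Let $K$ be the canonical class. The Riemann–Roch formula reads
$$\chi(E,E')=\operatorname{rk}E\,\operatorname{rk}E'\,\Big(1+\tfrac12\,\xi\cdot(\xi-K)-\Delta(E)-\Delta(E')\Big),\qquad \xi=\nu(E')-\nu(E).$$

On $Q$ we write $\deg\mathcal O(x,y)=\alpha x+\beta y$, so that $\alpha,\beta>0$ and $2\alpha\beta=1$. We put $d=1$ on $\mathbb P^2$ and $d=\alpha+\beta$ on $Q$. Since $d<-K\cdot\omega$, Serre duality gives
$$\operatorname{Ext}^2(E,E')=0\quad\text{if $E$, $E'$ are semistable and }\mu(E)-\mu(E')\leq d. \tag{2}$$

For a connection $A$, let $e^\pm(A)$ be the contributions of $F_A^\pm$ to $e(A)$. Then $e=e^++e^-$ and $e^+-e^-=\mathrm{ch}_2$.

## 2. Prioritary sheaves

### 2.1 Harder–Narasimhan polygons

Let $E$ be a torsion-free sheaf whose Harder–Narasimhan factors have ranks $r_i$ and slopes $\mu_1>\dots>\mu_k$. Its *polygon* is the least concave function on $[0,\operatorname{rk}E]$ lying above the points $(\operatorname{rk}E',\deg E')$ for $E'\subset E$. Put
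$$h(E)=\sum r_i\mu_i^2 .$$
This is the integral of the squared derivative of the polygon, and it is additive on direct sums. We say that $E$ is *narrow* if $\mu_1-\mu_k\leq d$. A subsheaf of colength $n$ has the same polygon as $E$, and its $\mathrm{ch}_2$ is $\mathrm{ch}_2(E)-n$.

If $f\leq g$ are two polygons with the same endpoints, then
$$\int g'^2-\int f'^2=\int(g'-f')^2+2\int f'(g-f)'.$$
The last term is non-negative, by integration by parts and concavity of $f$. So $h$ is a strictly increasing function of the polygon.

We use the following standard facts on flat families of torsion-free sheaves ([Sh], [HL, § 2.3]). Stability and semistability are open conditions. The polygon rises under specialization. Over a dense open subset of an integral base, the Harder–Narasimhan filtrations form a flat family.

These facts rest on Grothendieck's lemma: in a bounded family, the saturated subsheaves of degree bounded below form a bounded family. They remain valid when $\omega$ is not proportional to an integral class. Indeed $\omega$ is a positive combination of integral ample classes $H_j$. The $H_j$-degrees of subsheaves are bounded above, so a lower bound on the $\omega$-degree bounds each $H_j$-degree below.

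### 2.2 The generic prioritary sheaf

A torsion-free sheaf $E$ is *prioritary* if $\operatorname{Ext}^2(E,E(-1))=0$ on $\mathbb P^2$, or $\operatorname{Ext}^2(E,E(-1,0))=0$ on $Q$. The following theorem is due to Hirschowitz and Laszlo [HiL] for the plane and to Walter [Wa] for ruled surfaces.

*The stack of prioritary sheaves of a given class of rank at least $2$, if non-empty, is smooth and irreducible, and its generic sheaf is locally free.*

**Lemma 2.1.** *A narrow sheaf is prioritary. Every admissible class is the class of a narrow sheaf.*

*Proof.* By Serre duality we need $\operatorname{Hom}(E,E(-2))=0$ on $\mathbb P^2$, and $\operatorname{Hom}(E,E(-1,-2))=0$ on $Q$. Both twists have degree less than $-d$, which gives the first assertion. For the second, take a subsheaf of finite colength in a balanced bundle. $\square$

For $v$ admissible, let $h(v)$ be the value of $h$ on the generic prioritary sheaf of class $v$. By irreducibility and § 2.1,
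$$h(E)\geq h(v)\quad\text{for every prioritary sheaf $E$ of class $v$}, \tag{3}$$
with equality if and only if $E$ has the generic polygon.

**Lemma 2.2.** *If $v$ is admissible and $k\geq1$, then $kv$ is admissible and $h(kv)=k\,h(v)$.*

*Proof.* If $W$ is balanced then so is $W^{\oplus k}$, so $kv$ is admissible.

We use the deformation theory of filtered sheaves from [DLP, § 1] (see also [HL, § 2.A]). Let $E$ be prioritary, with its Harder–Narasimhan filtration, and let $\mathrm{gr}_i$ be the factors. There is an exact sequence
$$\operatorname{Ext}^1(E,E)\longrightarrow\operatorname{Ext}^1_+(E,E)\longrightarrow\operatorname{Ext}^2_-(E,E).$$
Here $\operatorname{Ext}_+$ is the abutment of a spectral sequence formed from the $\operatorname{Ext}(\mathrm{gr}_i,\mathrm{gr}_j)$ with $i<j$, and $\operatorname{Ext}_-$ is obtained likewise from those with $i\geq j$. Semistability gives $\operatorname{Ext}^0_+=0$, and (2) gives $\operatorname{Ext}^2_-=0$.

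Place $E$ at a point $s$ of a complete family with smooth base $S$, and consider the relative flag scheme at the given filtration. Its tangent space is the kernel of the surjection $T_sS\to\operatorname{Ext}^1_+(E,E)$, and its dimension is at least $\dim S-\dim\operatorname{Ext}^1_+(E,E)$. It is therefore smooth at this point, and immersed in $S$ with codimension $\dim\operatorname{Ext}^1_+(E,E)$.

The filtration of the generic sheaf $G$ of class $v$ extends to a neighbourhood, so $\operatorname{Ext}^1_+(G,G)=0$. The sheaf $G^{\oplus k}$ is prioritary, and its group $\operatorname{Ext}^1_+$ is a sum of $k^2$ copies of that of $G$. Its filtration thus extends to all nearby sheaves, with semistable factors by openness. Hence $G^{\oplus k}$ has the generic polygon of class $kv$. $\square$

### 2.3 Raising the second Chern class

**Lemma 2.3.** *Let $V$, $V'$ be stable bundles with $0<\mu(V)-\mu(V')\leq d$, and let $V_1\subset V$ have colength $n>0$. There is an extension*
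$$0\longrightarrow V'\longrightarrow E\longrightarrow V_1\longrightarrow0$$
*whose polygon lies below that of $V\oplus V'$ and is different from it.*

*Proof.* By (2) we have $\operatorname{Ext}^2(V,V')=0$. So $\operatorname{Ext}^1(V_1,V')$ surjects onto $\operatorname{Ext}^2(V/V_1,V')$, which is non-zero by Serre duality. Let $E$ be a non-split extension. A subsheaf of $E$ gives a subsheaf of $V'\oplus V_1$ of the same rank and degree, so the polygon of $E$ lies below that of $V\oplus V'$.

Suppose the polygons are equal. Then $E$ has a saturated subsheaf $E_1$ with the rank and degree of $V$. If $a$ is the rank of $E_1\cap V'$, then
$$\deg E_1\leq a\,\mu(V')+(\operatorname{rk}V-a)\,\mu(V),$$
so $a=0$. Thus $V'\to E/E_1$ is an injection of torsion-free sheaves of the same rank and degree. It is an isomorphism outside a finite set, hence everywhere because $V'$ is locally free. This splits the extension, a contradiction. $\square$

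**Lemma 2.4.** *Let $B$ be a polystable bundle of rank $r\geq2$, and let $n\geq1$. Exclude the case where $n=1$ and $B=L^{\oplus r}$ for a line bundle $L$. Then there is a polystable bundle of class $(r,c_1(B),\mathrm{ch}_2(B)-n)$.*

*Proof.* Suppose first that $B$ has a stable summand $V$ of rank at least $2$. A subsheaf of colength $n$ in $V$ is stable, hence prioritary. The generic prioritary sheaf of its class is then stable and locally free, and we substitute it for $V$.

Otherwise $B$ is a sum of line bundles of the same degree. Choose two summands $L_1$, $L_2$, non-isomorphic if possible. Let $w$ be the class of a subsheaf of colength $n$ in $L_1\oplus L_2$. It suffices to find a polystable bundle of class $w$. By the Hodge index theorem and our hypothesis,
$$4c_2(w)-c_1(w)^2=4n-\big(c_1(L_1)-c_1(L_2)\big)^2>4. \tag{4}$$

The generic prioritary sheaf $G$ of class $w$ is semistable and locally free. If it is stable we are done. If not, there is an exact sequence
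$$0\longrightarrow M_1\longrightarrow G\longrightarrow M_2\otimes\mathcal I_Z\longrightarrow0,$$
where $M_1$, $M_2$ are line bundles of the same degree and $Z$ is finite.

Such sequences form a bounded family dominating the base of a complete family. By generic smoothness we may assume that $M_1$ extends along every first order deformation of $G$. The natural map
$$\operatorname{Ext}^1(G,G)\longrightarrow\operatorname{Ext}^1(M_1,M_2\otimes\mathcal I_Z)$$
is then zero. It is also surjective, because $\operatorname{Ext}^2(M_2\otimes\mathcal I_Z,G)$ and $\operatorname{Ext}^2(M_1,M_1)$ vanish by (2).

So $H^1(N\otimes\mathcal I_Z)=0$, where $N=M_2\otimes M_1^{-1}$, and the length of $Z$ is at most $h^0(N)$. Since $\deg N=0$, either $Z$ is empty, or $N$ is trivial and $Z$ is one point. The second case gives $4c_2-c_1^2=4$, contrary to (4). In the first case $M_1\oplus M_2$ is polystable of class $w$. $\square$

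## 3. Minimizing connections

A stable bundle $V$ has a Hermitian–Einstein connection, unique up to gauge equivalence [Do], [UY]. Conversely, an irreducible Hermitian–Einstein connection defines a stable bundle [Ko]. Here *irreducible* means that there is no proper non-zero parallel subbundle. Such a connection has $e^+=\operatorname{rk}(V)\,\mu(V)^2/2$.

We always equip a direct sum $B$ of stable bundles with the sum of these connections. Its energy is
$$e(B)=h(B)-\mathrm{ch}_2(B). \tag{5}$$

### 3.1 Minimizing sequences

The results of this subsection are essentially known (cf. [HTY, § 4]).

**Lemma 3.1.** *If $v$, $v'$ have the same rank $r\geq2$ and the same $c_1$, then*
$$m(v)\leq m(v')+|\mathrm{ch}_2(v)-\mathrm{ch}_2(v')|.$$
*Moreover $m(v)\leq h(E)-\mathrm{ch}_2(v)$ for every torsion-free sheaf $E$ of class $v$.*

*Proof.* Cut off a connection in a radial gauge so that it becomes trivial on a ball of radius $\rho$. This changes the energy by $O(\rho^4)$. Insert in the ball a cut-off $SU(2)$ instanton or anti-instanton of charge one, of scale much smaller than $\rho$. This changes $c_2$ by $\pm1$ and adds $1+o(1)$ to the energy. The first inequality follows by repetition.

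For the second, refine the Harder–Narasimhan filtration of $E$ to one with stable torsion-free factors, and let $B$ be the sum of their double duals. Then $h(B)=h(E)$ and $\mathrm{ch}_2(B)=\mathrm{ch}_2(v)+n$ with $n\geq0$. So $m(v)\leq e(B)+n=h(E)-\mathrm{ch}_2(v)$. $\square$

Sedlacek's theorem [Se], for the unitary group, is as follows.

*Let $(A_k)$ be a minimizing sequence on a Hermitian bundle over $X$. There is a smooth Yang–Mills connection $A_\infty$, on a Hermitian bundle over $X$ with the same rank and first Chern class, such that a subsequence converges to $A_\infty$ weakly in $W^{1,2}$, in local gauges outside a finite set.*

This is what we mean by a weak limit.

**Lemma 3.2.** *Let $A_\infty$, of class $v'$, be a weak limit of a minimizing sequence of class $v$. Then $A_\infty$ is a minimizer, and*
$$m(v)=e(A_\infty)+|\mathrm{ch}_2(v')-\mathrm{ch}_2(v)|. \tag{6}$$

*Proof.* The curvatures converge weakly in $L^2$ in the local gauges. So the numbers $\varepsilon^\pm=\lim e^\pm(A_k)-e^\pm(A_\infty)$ are non-negative. Their sum is $m(v)-e(A_\infty)$ and their difference is $\mathrm{ch}_2(v)-\mathrm{ch}_2(v')$. Using Lemma 3.1 we get
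$$m(v)\geq e(A_\infty)+|\mathrm{ch}_2(v')-\mathrm{ch}_2(v)|\geq m(v')+|\mathrm{ch}_2(v')-\mathrm{ch}_2(v)|\geq m(v).\qquad\square$$

### 3.2 Self-dual factors

We call a connection *projectively self-dual* (resp. *anti-self-dual*) if the trace of its curvature is harmonic and the trace-free part is self-dual (resp. anti-self-dual). Harmonic $2$-forms on $X$ are parallel and of type $(1,1)$. So the projectively anti-self-dual connections are the Hermitian–Einstein connections.

Stern's theorem [St, Theorem 1.1] is as follows.

*If $A$ is a minimizer on a compact oriented homogeneous four-manifold, the adjoint bundle has parallel subbundles $\mathfrak k^+$, $\mathfrak k^-$ such that $[\mathfrak k^+,\mathfrak k^-]=0$ and $F_A^\pm$ takes values in $\mathfrak k^\pm$.*

**Lemma 3.3.** *A minimizer on $X$ is a direct sum of tensor products $V_j\otimes U_j$. Here $V_j$ is a stable bundle, and $U_j$ is either the trivial line bundle or a bundle of rank at least $2$ with an irreducible projectively self-dual connection.*

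*Proof.* A parallel summand of a minimizer is a minimizer. We may therefore assume that $(E,A)$ is irreducible.

Let $\mathcal A^\pm\subset\operatorname{End}E$ be the bundles of unital complex algebras generated by $\mathfrak k^\pm$. They are parallel and commute with each other. They are closed under adjoints, so their fibres are semisimple.

Since $X$ is simply connected, the holonomy group is connected. Its Lie algebra lies in $\mathfrak k^++\mathfrak k^-$ by the Ambrose–Singer theorem. Irreducibility and Burnside's theorem give $\mathcal A^-\mathcal A^+=\operatorname{End}E$. The centres of $\mathcal A^\pm$ are then scalar, so these are bundles of matrix algebras and $\operatorname{End}E=\mathcal A^-\otimes\mathcal A^+$.

As $H^3(X,\mathbb Z)=0$, we can write $\mathcal A^-=\operatorname{End}V$ and $\mathcal A^+=\operatorname{End}U$ for Hermitian bundles $V$, $U$. Lift the connections to $V$ and $U$ so that the traces of their curvatures are harmonic. Since $F_A^\pm$ commutes with $\mathcal A^\mp$, the connection on $V$ is projectively anti-self-dual and that on $U$ is projectively self-dual.

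Now $E=V\otimes U\otimes L$ for a line bundle $L$ with unitary connection. The curvature of $L$ is harmonic because $\operatorname{tr}F_A$ is. We absorb $L$ into $V$, and also $U$ if it has rank one. Both factors are irreducible because $E$ is. $\square$

**Lemma 3.4.** *1 – Let $B$ be a direct sum of stable bundles, and $N$ a balanced bundle with the same rank and $c_1$. Then $e(N)\leq e(B)$.*

*2 – Let $U$ be a bundle of rank $s\geq2$ with an irreducible projectively self-dual connection, and $N$ a balanced bundle with the same rank and $c_1$. Then*
$$e(N)<e(U),\qquad \mathrm{ch}_2(N)<\mathrm{ch}_2(U).$$

*Proof.* A stable bundle $V$ of rank $s\geq2$ has $s^2(1-2\Delta(V))=\chi(V,V)\leq1$ by (2). Hence
$$\Delta(V)\geq 3/8. \tag{7}$$

*The plane.* For a balanced bundle $N=\bigoplus\mathcal O(a_i)$ of rank $s$ and slope $\mu$, the number $-2\Delta(N)$ is the variance of the $a_i$, which is at most $1/4$. So
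$$e(N)=\mathrm{ch}_2(N)\leq s\Big(\frac{\mu^2}2+\frac18\Big). \tag{8}$$
A stable bundle of rank $s$ and slope $\mu$ has energy $s(\mu^2/2+\Delta)$. By (7) and (8), replacing each summand of $B$ by a balanced bundle does not increase the energy. Among sums of line bundles of given rank and degree, $\frac12\sum a_i^2$ is least for the balanced one. This proves 1.

The Fubini–Study metric is self-dual with positive scalar curvature. By [AHS, § 6], the deformation complex of a self-dual connection therefore has $H^2=0$. For the irreducible $PU(s)$-connection defined by $U$ we also have $H^0=0$, and the index formula of [AHS] gives
$$0\leq\dim H^1=-4s^2\Delta(U)-(s^2-1).$$
Thus $-\Delta(U)\geq3/16$. Harmonic $2$-forms on $\mathbb P^2$ are self-dual, so
$$e(U)=\mathrm{ch}_2(U)\geq s\Big(\frac{\mu^2}2+\frac3{16}\Big).$$
Comparison with (8) proves 2.

*The quadric.* Decompose the curvature of any unitary connection orthogonally as
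$$F=f_1\,\mathrm{vol}_1+f_2\,\mathrm{vol}_2+F_{\rm mix},$$
where $\mathrm{vol}_1$, $\mathrm{vol}_2$ are the area forms of the factors.

On a sphere $\mathbb P^1\times\{y\}$ the connection defines a holomorphic bundle $\bigoplus\mathcal O(a_i)$, with $\sum a_i$ fixed by $c_1$. By the Atiyah–Bott inequality [AB, § 8], the integral of $|f_1|^2$ over this sphere is at least its value for the sum of the constant curvature connections on the $\mathcal O(a_i)$. That value is proportional to $\sum a_i^2$, so it is least in the balanced case. The same holds for $f_2$.

The bundle $N$ attains both bounds and has $F_{\rm mix}=0$. So every connection with the rank and $c_1$ of $N$ has energy at least $e(N)$, and equality forces $F_{\rm mix}=0$. This proves 1.

The connection on $U$ is Yang–Mills. If it had $F_{\rm mix}=0$, the equations $d_AF=0$ and $d_A{*F}=0$ would say that $f_1$ and $f_2$ are parallel. By irreducibility they would be scalar. Then $U$ would be projectively flat, hence reducible because $Q$ is simply connected. So $e(N)<e(U)$.

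Finally $\sigma^*U$ is irreducible and projectively anti-self-dual, so $-\Delta(U)=\Delta(\sigma^*U)\geq3/8$ by (7). For $N=\bigoplus\mathcal O(a_i,b_i)$, the number $-\Delta(N)$ is the covariance of the $a_i$ and the $b_i$, which is at most $1/4$. Hence $\mathrm{ch}_2(N)<\mathrm{ch}_2(U)$. $\square$

### 3.3 Sums of stable bundles

A sum of stable bundles need not be prioritary, so (3) does not apply to it directly. The next lemma removes this difficulty.

**Lemma 3.5.** *Let $v$ be admissible. Let $B$ be a direct sum of stable bundles with the rank and $c_1$ of $v$, and let $n\geq0$ be an integer such that $\mathrm{ch}_2(B)-n\leq\mathrm{ch}_2(v)$. Then*
$$e(B)+n\ \geq\ h(v)-\mathrm{ch}_2(v).$$
*If equality holds, $B$ is narrow.*

*Proof.* Let $W$ be a balanced bundle with the rank and $c_1$ of $v$, such that $\mathrm{ch}_2(W)\geq\mathrm{ch}_2(v)$. Choose a compact set $R\subset H^2(X,\mathbb R)$ containing $\nu(V)$ for all stable summands $V$ of $B$ and $W$. We take for $R$ an interval on $\mathbb P^2$, and a rectangle with sides parallel to the axes on $Q$. Let $\mathcal S$ be the finite set of those twists $V$ of these summands by line bundles which satisfy $\nu(V)\in R$.

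Consider the polyhedron $\Pi$ of families of non-negative real numbers $((t_V)_{V\in\mathcal S},\tau)$ such that
$$\sum t_V\operatorname{rk}V=r,\qquad \sum t_V\,c_1(V)=c_1(v), \tag{9}$$
$$\sum t_V\,\mathrm{ch}_2(V)-\tau\ \leq\ \mathrm{ch}_2(v). \tag{10}$$
It is defined over $\mathbb Q$, and contains the point given by $(B,n)$. The linear function
$$\Phi=\sum t_V\,e(V)+\tau$$
is non-negative on $\Pi$. It therefore attains its minimum at a vertex, which is a rational point. We call a point of $\Pi$ *optimal* if it minimizes $\Phi$.

*Step 1. At an optimal point, if $t_V>0$ and $t_{V'}>0$, then $\mu(V)-\mu(V')\leq d$.*

Suppose that $g=\mu(V)-\mu(V')>d$. Let $L$ be a line bundle, of degree $l$, such that $V\otimes L^{-1}$ and $V'\otimes L$ belong to $\mathcal S$. For small $\varepsilon>0$, transfer the weight $\varepsilon/\operatorname{rk}V$ from $V$ to $V\otimes L^{-1}$, and the weight $\varepsilon/\operatorname{rk}V'$ from $V'$ to $V'\otimes L$.

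This preserves (9). The weighted sums of $h$ and of $\mathrm{ch}_2$ change respectively by
$$a=2\varepsilon\,l\,(l-g),\qquad b=\varepsilon\Big(c_1(L)^2-c_1(L)\cdot\big(\nu(V)-\nu(V')\big)\Big).$$
By (5), $\Phi$ changes by $a-b$.

On $\mathbb P^2$ take $L=\mathcal O(1)$. The twists belong to $\mathcal S$ because $g>1$. We find $b=a-b=\varepsilon(1-g)<0$. So we stay in $\Pi$ and $\Phi$ decreases, a contradiction.

On $Q$ write $\nu(V)-\nu(V')=(x,y)$. Since $\alpha x+\beta y>\alpha+\beta$, one of $x$, $y$ exceeds $1$, and by symmetry we may assume $y>1$. Take $L=\mathcal O(0,1)$, so that the twists again belong to $\mathcal S$. Using $2\alpha\beta=1$ we find
$$a=2\varepsilon\beta(\beta-g)<0,\qquad b=-\varepsilon x,\qquad a-b=2\varepsilon\beta^2(1-y)<0.$$
If $x\geq0$, we stay in $\Pi$ and $\Phi$ decreases. If $x<0$, we also increase $\tau$ by $b$. The left side of (10) is then unchanged, and $\Phi$ changes by $a<0$. Both cases contradict optimality.

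*Step 2. There is a rational optimal point at which (10) is an equality.*

Let $z$ be a rational optimal point. Clearing denominators and applying Lemma 3.4, 1, gives $\Phi(z)\geq e(W)$. The point $z_W$ given by $(W,0)$ satisfies (9) and the reverse of (10). The segment from $z$ to $z_W$ thus contains a rational point where (10) is an equality. This point lies in $\Pi$, and the value of $\Phi$ there is at most $\Phi(z)$. So it is optimal.

*Step 3. Conclusion.*

Take the point of Step 2, and let $k$ be a common denominator of its coordinates. Let $E$ be a subsheaf of colength $k\tau$ in $\bigoplus V^{\oplus kt_V}$. It has class $kv$. It is narrow by Step 1, hence prioritary. By (5), (3) and Lemma 2.2,
$$k\min_\Pi\Phi=h(E)-k\,\mathrm{ch}_2(v)\ \geq\ h(kv)-k\,\mathrm{ch}_2(v)=k\big(h(v)-\mathrm{ch}_2(v)\big).$$
Since $e(B)+n\geq\min_\Pi\Phi$, the inequality follows. In case of equality $(B,n)$ is optimal, and $B$ is narrow by Step 1. $\square$

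### 3.4 Proof of Theorem A

Let $A_\infty$, of class $v'$, be either a weak limit of a minimizing sequence of class $v$, or a minimizer of class $v$. In both cases it is a minimizer satisfying (6). Write it as $\bigoplus V_j\otimes U_j$ by Lemma 3.3.

Let $N_j$ be a balanced bundle with the rank and $c_1$ of $U_j$, and put $B=\bigoplus V_j\otimes N_j$. This is a direct sum of stable bundles with the rank and $c_1$ of $v$.

For connections whose curvatures have harmonic trace we have
$$e(V\otimes U)=\operatorname{rk}U\;e(V)+\operatorname{rk}V\;e(U)+\langle c_1(V),c_1(U)\rangle,$$
where the bracket is the $L^2$ product of the harmonic representatives. The same formula holds for $\mathrm{ch}_2$, with the intersection product in place of the bracket. By Lemma 3.4, 2, it follows that
$$e(B)\leq e(A_\infty),\qquad \mathrm{ch}_2(B)\leq\mathrm{ch}_2(v'),$$
and the first inequality is strict if some $U_j$ has rank at least $2$.

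Put $n=\max(0,\mathrm{ch}_2(v')-\mathrm{ch}_2(v))$. Then $\mathrm{ch}_2(B)-n\leq\mathrm{ch}_2(v)$. Apply Lemma 3.5, then (6), then Lemma 3.1 for the sheaf $G$. This gives
$$h(v)-\mathrm{ch}_2(v)\leq e(B)+n\leq e(A_\infty)+|\mathrm{ch}_2(v')-\mathrm{ch}_2(v)|=m(v)\leq h(v)-\mathrm{ch}_2(v).$$
All these inequalities are therefore equalities, which proves 1.

It follows also that every $U_j$ is trivial, so $A_\infty$ is the connection of $B$. Moreover
$$B\text{ is narrow},\qquad \mathrm{ch}_2(B)=\mathrm{ch}_2(v)+n,\qquad h(B)=h(v). \tag{11}$$

Suppose that $A_\infty$ is a minimizer of class $v$. Then $B$ is a prioritary bundle of class $v$ with $h(B)=h(v)$, so it has the generic polygon by (3). Conversely, a sum of stable bundles of class $v$ with this polygon has energy $m(v)$ by (5). This proves 2.

We now show that *if $n>0$, then $B$ is polystable*. Otherwise $B=V\oplus V'\oplus B''$, with $V$, $V'$ stable and $0<\mu(V)-\mu(V')\leq d$. Let $E$ be the extension given by Lemma 2.3. Its Harder–Narasimhan slopes lie between $\mu(V')$ and $\mu(V)$. So $E\oplus B''$ is narrow, hence prioritary. It has class $v$, and
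$$h(E\oplus B'')<h(B)=h(v).$$
This contradicts (3).

If $B$ is polystable, then $h(v)=h(B)=r\mu^2$, which means that $G$ is semistable. So if $G$ is not semistable we have $n=0$, and $A_\infty$ is a minimizer of class $v$ by (11). This proves 3. $\square$

**Remark.** Suppose that $X=Q$ and $\alpha/\beta$ is rational. By Theorem A and Lemma 3.1, $m(v)$ is the least value of $\sum(r_i\mu_i^2-\mathrm{ch}_2(v_i))$ over all decompositions $v=\sum v_i$ into classes of Gieseker-semistable sheaves, of ranks $r_i$ and slopes $\mu_i$. If $\nu(v_i)=(x,y)$, the corresponding term equals $r_i(\alpha^2x^2+\beta^2y^2+\Delta(v_i))$, and $\Delta(v_i)\geq0$ by Bogomolov's inequality. So only finitely many decompositions lie below a given value. Coskun and Huizenga [CH] give an algorithm deciding which classes contain semistable sheaves. Hence $m(v)$ is obtained by a finite computation.

### 3.5 Proof of Theorem B

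Suppose first that $v$ is admissible. Take a weak limit of a minimizing sequence, and let $B$, $n$ be as in (11). If $n=0$, then $B$ gives a minimizer of class $v$.

If $n>0$, then $B$ is polystable. Lemma 2.4 provides a polystable bundle of class $v$, which gives a minimizer by (1), unless $n=1$ and $B=L^{\oplus r}$. In that case $v$ is the class of $E_0\otimes L$, with $c_1(E_0)=0$ and $c_2(E_0)=1$.

Conversely, let $v$ be such a class. It contains the semistable sheaf $(\mathcal I_x\oplus\mathcal O^{\oplus r-1})\otimes L$, so its generic prioritary sheaf is semistable. By Theorem A, a minimizer would give a polystable bundle of class $v$, and hence one with $c_1=0$ and $c_2=1$.

Write the latter as $\mathcal O^{\oplus a}\oplus B'$, where $B'$ has no trivial summand. Then $H^0(B')=H^2(B')=0$, so $\operatorname{rk}B'-1=\chi(B')\leq0$. But a bundle of rank at most one has $c_2=0$. So there is no minimizer.

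This settles the admissible classes. On $Q$ the other classes reduce to these by the isometry $\sigma$, which exchanges the excluded classes with $c_2(E_0)=1$ and $c_2(E_0)=-1$.

It remains to treat a non-admissible class $v$ on $\mathbb P^2$. We have $e=\mathrm{ch}_2(v)+2e^-$, so it suffices to produce a self-dual connection. Let $W$ be the balanced bundle with the rank and $c_1$ of $v$. Its connection is self-dual, and $c_2(v)=c_2(W)-n$ with $n>0$.

We use Taubes' gluing theorem ([Ta], in the form given in [DK, §§ 7.2, 8.2]). It applies to a self-dual connection of rank two, possibly reducible, whose trace-free deformation complex has $H^2=0$. It gives a self-dual connection with the same determinant and with $c_2$ smaller by one. On $\mathbb P^2$ the vanishing of $H^2$ always holds [AHS, § 6]. Applying the theorem $n$ times to a rank two summand of $W$ gives the required connection. $\square$

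### 3.6 Proof of Theorem C

In case 1 there is a semistable sheaf of class $v$. For $\Delta\geq\delta(\mu)$ this is the existence theorem of Drézet and Le Potier [DLP]. Suppose that $\mu=\mu_F$ and $\Delta\geq\Delta_F$. The rank and degree of $F$ are coprime, so $r_F$ divides $r$, and we take a subsheaf of finite colength in $F^{\oplus r/r_F}$. The generic prioritary sheaf is thus semistable, and 1 follows from Theorem A.

For the other cases we need the *triads* of exceptional bundles. They are constructed recursively from the triples $(\mathcal O(a),T_{\mathbb P^2}(a-1),\mathcal O(a+1))$, $a\in\mathbb Z$. A triad $(E_0,E_1,E_2)$ gives rise to the triads $(E_0,E',E_1)$ and $(E_1,E'',E_2)$, where
$$E'=\ker\big(E_1\otimes\operatorname{Hom}(E_1,E_2)\to E_2\big),\qquad E''=\operatorname{coker}\big(E_0\to E_1\otimes\operatorname{Hom}(E_0,E_1)^*\big).$$
In a triad the slopes increase and differ by at most $1$, and $\chi(E_j,E_i)=0$ for $i<j$.

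Drézet [Dr, Theorems A and C] determined the generic prioritary sheaf $G$ as follows (see also [CH, § 1]).

- In case 2, $p$ is a positive integer with $pr_F<r$, and $G\simeq F^{\oplus p}\oplus U_0$, where $U_0$ is a semistable bundle with $|\mu(U_0)-\mu_F|<x_F$. We have $\chi(F,U_0)=0$ if $\mu<\mu_F$, and $\chi(U_0,F)=0$ if $\mu>\mu_F$.
- In case 3, $v=\sum n_i[E_i]$ for some triad and some integers $n_i\geq0$, and then $G\simeq\bigoplus E_i^{\oplus n_i}$.

In case 2 the summand $F^{\oplus p}$ has rank $\lambda r$. So $\mu(U_0)-\mu=\frac{\lambda}{1-\lambda}(\mu-\mu_F)$, and
$$h(G)=r\Big(\mu^2+\frac\lambda{1-\lambda}(\mu-\mu_F)^2\Big).$$
In case 3 we have $m(v)=\sum n_i\,e(E_i)$, with $e(E_i)=\operatorname{rk}(E_i)\big(\mu(E_i)^2/2+\Delta(E_i)\big)$. Theorem A thus gives both formulas for $m(v)$. It also shows that the bundles listed in the statement give minimizers.

Conversely, let $B$ be a sum of stable bundles giving a minimizer. Group the summands of $B$ and $G$ by slope, as $B=\bigoplus B_i$ and $G=\bigoplus G_i$. By Theorem A, $B_i$ and $G_i$ have the same rank and degree. We claim that they have the same class.

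This is clear if there is only one slope. Otherwise fix $i$ and choose $j\neq i$. If $\mu(G_i)>\mu(G_j)$, semistability and (2) give
$$\chi(B_i,G_j)\leq0=\chi(G_i,G_j).$$
If $\mu(G_i)<\mu(G_j)$, they give $\chi(G_j,B_i)\leq0=\chi(G_j,G_i)$. In either case Riemann–Roch yields $\mathrm{ch}_2(B_i)\leq\mathrm{ch}_2(G_i)$. The sums over $i$ of the two sides are equal, which proves the claim.

Finally, suppose that $G_i=E^{\oplus k}$ with $E$ exceptional. Then $\chi(E,B_i)=k$ and $\operatorname{Ext}^2(E,B_i)=0$, so $\dim\operatorname{Hom}(E,B_i)\geq k$. Since $B_i$ is polystable of slope $\mu(E)$ and rank $k\operatorname{rk}E$, we get $B_i\simeq E^{\oplus k}$. So $B$ has the stated form in cases 2 and 3. In case 3, uniqueness up to gauge equivalence follows from the uniqueness of Hermitian–Einstein connections. $\square$
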